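\documentclass[11pt]{article}
\usepackage[a4paper, margin = 3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\epsilon=\varepsilon
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{\sc\Large Teichm\"uller space is not quasi-isometric to a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a Teichm\"uller space of finite complex dimension at least two, with the Teichm\"uller distance, is not quasi-isometric to any convex domain in $\C^N$ with the Kobayashi distance. This strengthens Markovic's theorem, conjectured by Siu, that Teichm\"uller space is not biholomorphic to a bounded convex domain.

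The proof does not use the complex structure of Teichm\"uller space. We derive the result from a theorem about metric spaces that contain a cusp made of sup-metric products of hyperbolic planes and horoballs. If such a space is quasi-isometric to a convex domain, then the domain can be rescaled to a translation invariant one without entering the cusp.
\end{abstract}

{\small {\bf Keywords:} Teichm\"uller space, convex domains, Kobayashi distance, quasi-isometries, product regions, rescaling}

{\small {\bf Subject Classification:} Primary 32G15; Secondary 32F45, 51F30}

\section{Introduction}
A classical problem about Teichm\"uller space is whether it has a convex realisation. Let $\T_{g,m}$ be the Teichm\"uller space of surfaces of genus $g$ with $m$ punctures. It is biholomorphic to a bounded domain in $\C^n$, where $n=3g-3+m$, and its Kobayashi distance is the Teichm\"uller distance \cite{Ro}. For $n=1$ it is the disc. Confirming a conjecture of Siu, Markovic \cite{Ma} proved that $\T_{g,0}$ is not biholomorphic to a bounded convex domain if $g\geq 2$; see \cite{GM} for low-dimensional cases. As biholomorphic maps are isometries, one is led to ask whether the obstruction lies in the fine structure of the distance, or is already visible at large scale. Can Teichm\"uller space be made convex if bounded distortion is allowed? We answer this question in all dimensions.

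\begin{theorem}\label{thm:teich}
If $3g-3+m\geq 2$, then $\T_{g,m}$ with the Teichm\"uller distance is not quasi-isometric to $(\Omega,k_\Omega)$ for any convex domain $\Omega\subseteq\C^N$ and any $N$.
\end{theorem}

Here $k_\Omega$ is the Kobayashi distance. The domain may be unbounded, its boundary need not be smooth, and the quasi-isometry need not be continuous or equivariant. The Bergman, K\"ahler--Einstein and McMullen metrics on $\T_{g,m}$ are bi-Lipschitz to the Teichm\"uller metric \cite{Mc,Ye}, so the theorem applies to them as well.

Markovic's theorem has been extended in other directions. Gupta and Seshadri \cite{GS} showed that a bounded realisation of $\T_{g,0}$ has no locally strictly convex boundary point, and strictness was recently removed, see \cite{Loc} and also \cite{LPW,PW}. Kuai, Liu and Wu showed that a bounded convex domain with a finite volume quotient is symmetric, which gives another proof of Markovic's theorem (see the introduction of \cite{Loc}). These results concern holomorphic maps. A quasi-isometry preserves neither the equality of the Carath\'eodory and Kobayashi distances, on which \cite{Ma} rests, nor analytic discs, nor the automorphism group. As far as we know the coarse problem has not been treated before.

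The feature of Teichm\"uller space that we exploit is Minsky's theorem \cite{Mi} that its thin parts are products with the sup-metric, up to an additive error. To describe what we need, let $\HH$ be the upper half-plane with the metric $|d\zeta|/(2\im\zeta)$, give $\HH^n$ the sup-metric, and let $B:=\{\im\zeta\geq 1\}$. Write $P_0:=B^n$, and for $i=1,\ldots,n$ let $P_i$ be obtained from $P_0$ by replacing the $i$-th factor by $\HH$. The {\em depth} of $p\in P_i$ is its distance to $\HH^n\setminus P_i$. Given a metric space $(M,d)$ and $M_0\subseteq M$, a {\em cusp of rank $n$ relative to $M_0$} is a family of maps $\psi_i\colon P_i\to M$, $i=0,\ldots,n$, with the following properties.
\begin{enumerate}[(C1)]
\item Each $\psi_i$ preserves distances up to an additive constant. If $p\in P_i$ has depth $t$, then $\psi_i(P_i)$ contains the open ball of radius $t$ about $\psi_i(p)$.
\item For $i\geq 1$ there is a map $g_i\colon B\to\HH$ with $\psi_0(p)=\psi_i(p_1,\ldots,g_i(p_i),\ldots,p_n)$ for all $p\in P_0$.
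\item For $i\geq 1$ there is a union $U_i\subset \HH$ of disjoint open horoballs such that $d(\psi_i(p),M_0)$ stays bounded when $p_i$ ranges over $\HH\setminus U_i$ and the other coordinates are fixed.
\end{enumerate}
We call a convex domain {\em hyperbolic} if it contains no complex affine line. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that $(M,d)$ has a cusp of rank $n\geq 2$ relative to $M_0$, and that $F\colon M\to(\Omega,k_\Omega)$ is a quasi-isometry, where $\Omega\subset\C^N$ is a hyperbolic convex domain. Then there exist points $x_j\in F(M_0)$ and affine automorphisms $A_j$ of $\C^N$ with $A_jx_j=0$, such that $A_j\Omega$ converges to a hyperbolic convex domain $D\ni 0$ with $D+\R v=D$ for some $v\neq 0$.
\end{theorem}

Producing translations by rescaling is an idea of Frankel \cite{Fr1}. It was applied to Teichm\"uller space in \cite{GS}, where it is played against the discreteness of the automorphism group. We use instead the quasi-isometric rigidity theorem of Eskin, Masur and Rafi \cite{EMR} and Bowditch \cite{Bo}. The content of Theorem \ref{thm:main} is that the points $x_j$ can be taken in $F(M_0)$. Deep in the cusp the space resembles the polydisc, and translations there contradict nothing.

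We follow a hyperbolic plane in the cusp along which the depth is constant, and show that a neighbourhood of its image in $\Omega$ carries too much Lebesgue measure to stay near the places where the boundary bends. The main estimate, Proposition \ref{prop:model}, concerns convex domains that are quasi-isometric to the polydisc. It combines the splitting theorem of Kleiner and Leeb \cite{KL} with the integration of holomorphic volume forms over flats. The topological treatment of flats in asymptotic cones also goes back to \cite{KL}, and the differentiation of Lipschitz maps through a countable family of functions is as in \cite{AK}.

\section{The coarse geometry of convex domains}
Let $\Omega\subset\C^N$ be a hyperbolic convex domain. We normalise $k=k_\Omega$ so that on $\HH$ it is the distance above. The space $(\Omega,k)$ is proper and geodesic, its balls are convex, and by Lempert's theorem $k$ equals the Carath\'eodory distance, see \cite{Ba,JP,Le}.

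The domain is the intersection of the sets $\{\re\ell>0\}$, where $\ell$ ranges over the complex affine functions with positive real part on $\Omega$. For $x\in\Omega$ define the norm
\[
\|e\|_x:=\sup_\ell\frac{|\ell'(e)|}{\re\ell(x)},
\]
and let $I_x$ be its open unit ball. So $I_x$ is the largest balanced set with $x+I_x\subseteq\Omega$, and the infinitesimal Kobayashi metric is at most $\|\cdot\|_x$. The Schwarz--Pick lemma gives $\re\ell(y)\geq e^{-2k(x,y)}\re\ell(x)$ and $|\ell(y)-\ell(x)|\leq (e^{2k(x,y)}-1)\re\ell(x)$. Hence
\begin{equation}\label{harnack}
\Omega-y\supseteq e^{-2k(x,y)}(\Omega-x)\mbox{\quad and\quad}\|y-x\|_x\leq e^{2k(x,y)}-1.
\end{equation}

Now fix $v\neq 0$. A bar will denote the image in $\C^N/\C v$. We normalise Lebesgue measure on this quotient so that Fubini's theorem holds with the area measure in $\zeta$ on the lines $x+\zeta v$. Put
\[
\Sigma_x:=\{\zeta\in\C\colon x+\zeta v\in\Omega\},\quad h(x):=\frac{1}{\|v\|_x},\quad m(x):=\vol(I_x),\quad \mu(x):=\vol(\bar I_x).
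\]
So $h(x)$ is the distance from $0$ to $\partial\Sigma_x$, and $h$ is concave. By (\ref{harnack}) the functions $\log h$, $\log m$ and $\log\mu$ are $4N$-Lipschitz, and the ball of radius $t$ about $x$ has volume at most $e^{4Nt}m(x)$. The fibres of $I_x\to\bar I_x$ have diameter at most $2h(x)$, and over $\frac12\bar I_x$ they contain a disc of radius $h(x)/2$. Thus, with constants depending only on $N$,
\begin{equation}\label{fubini}
m(x)\asymp h(x)^2\mu(x).
\end{equation}

We call $x$ {\em $\Phi$-long} if $\Sigma_x$ contains a closed segment with midpoint $0$ and length $2\Phi h(x)$. We call it {\em $\Phi$-flat} if $\Sigma_x$ contains a closed half-disc with centre $0$ and radius $\Phi h(x)$. These notions depend only on the line $\C v$. By (\ref{harnack}), if $x$ is $\Phi$-long or $\Phi$-flat, then $y$ has the same property with $e^{-4k(x,y)}\Phi$ in place of $\Phi$.

We say that $\Omega$ is {\em normalised} if $0\in\Omega$ and $I_0$ lies between the Euclidean balls of radius $1$ and $N$. By John's theorem any point can be moved to $0$ by an affine map that normalises the domain. The following compactness theorem is due to Frankel \cite{Fr2}, see also \cite{Zi}.

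\begin{lemma}\label{frankel}
Every sequence of normalised convex domains in $\C^N$ has a subsequence that converges in the local Hausdorff topology to a hyperbolic convex domain $D\ni0$. Along it the Kobayashi distances and the norms $\|e\|_x$ converge locally uniformly.
\end{lemma}

Suppose that in this lemma $0$ is $\Phi_j$-long in the $j$-th domain with respect to $v_j$, where $\Phi_j\to\infty$. Multiplying $v_j$ by a scalar, we may assume that $h(0)=1$ and the segment is real, and along a subsequence $v_j\to v\neq0$. Then $D+\R v=D$ by convexity. If $0$ is $\Phi_j$-flat, we obtain in the same way
\begin{equation}\label{half}
D+\zeta v\subseteq D\mbox{\quad whenever }\im\zeta\geq0.
\end{equation}

\begin{lemma}\label{lipschitz}
Every coarsely Lipschitz map $f\colon\HH^n\to\Omega$ lies at bounded distance from a Lipschitz map. If $f$ is a quasi-isometry, then $N=n$.
\end{lemma}
\begin{proof}
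Take a uniformly Lipschitz partition of unity $(\chi_\alpha)$ of bounded multiplicity, subordinate to balls of radius $2$ with centres $p_\alpha$, and put $q:=\sum_\alpha\chi_\alpha f(p_\alpha)$. As balls in $\Omega$ are convex, $q$ is at bounded distance from $f$. Its derivative at $p$ is $\sum_\alpha (f(p_\alpha)-q(p))\,d\chi_\alpha$, which is bounded in $\|\cdot\|_{q(p)}$ by (\ref{harnack}). So $q$ is Lipschitz.

Balls in $\HH^n\subset\C^n$ are convex too, so a quasi-inverse of $f$ can be made continuous in the same way. The straight-line homotopies from the two compositions to the identity move points a bounded distance, and hence are proper. Thus $\R^{2n}$ and $\R^{2N}$ are properly homotopy equivalent, which gives $N=n$.
\end{proof}

Close to the boundary, few points fail to be long.

\begin{lemma}\label{planar}
For $x\in\Omega$, $\Phi\geq1$ and $\delta>0$, the set of $\zeta\in\Sigma_x$ such that $h(x+\zeta v)\leq\delta$ and $x+\zeta v$ is not $\Phi$-long has area at most $18\pi^2\Phi^3\delta^2$.
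\end{lemma}
\begin{proof}
Let $\kappa$ be the curvature measure of $\Sigma:=\Sigma_x$, which assigns to a subset of $\partial\Sigma$ the length of its set of outer unit normals. Its total mass is at most $2\pi$. Let $\zeta$ be in the given set, and let $t\leq\delta$ be its distance to $\partial\Sigma$. After a Euclidean isometry we may assume that $\zeta=it$, that $0\in\partial\Sigma$ with outer normal $-i$, and that $s+it\in\partial\Sigma$ for some $0<s\leq\Phi t$.

Let $\nu$ be an outer unit normal at $s+it$. As $\Sigma$ contains the open disc of radius $t$ about $\zeta$, we have $s\re\nu\geq t$, so $\re\nu\geq1/\Phi$. The supporting line at $s+it$ therefore confines the boundary arc from $0$ to $s+it$ to the rectangle $[0,2\Phi t]\times[0,t]$. Along this closed arc the normal turns from $-i$ to $\nu$. So the disc of radius $3\Phi\delta$ about $\zeta$ has $\kappa$-measure at least $1/\Phi$. The integral of the $\kappa$-measure of this disc over all $\zeta\in\C$ is at most $2\pi\cdot 9\pi\Phi^2\delta^2$, and the lemma follows.
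\end{proof}

\subsection{Domains quasi-isometric to the polydisc}
Fix $n\geq2$ and $K\geq1$. A {\em model} is a triple $(D,v,q)$, where $D\subset\C^n$ is a hyperbolic convex domain satisfying (\ref{half}) with $v\neq 0$, and $q\colon\HH^n\to D$ is a map with $K$-dense image such that
\begin{equation}\label{qi}
K^{-1}d(p,p')-K\leq k(q(p),q(p'))\leq Kd(p,p').
\end{equation}
Choose $\pi=(\pi_1,\ldots,\pi_n)\colon D\to\HH^n$ with $k(q\pi(y),y)\leq K$. Then $d(\pi q(p),p)\leq2K^2$. We write $\pi':=(\pi_2,\ldots,\pi_n)$, and we write points of $\HH^n$ as $(a,z)$ with $a\in\HH$ and $z\in\HH^{n-1}$.

For the rest of this section, the constants in $O(\cdot)$ and the constants $c>0$ depend only on $n$ and $K$. The number $\epsilon>0$ is taken small in terms of $n$ and $K$, and $L$ is then taken large in terms of $n$, $K$ and $\epsilon$. In particular, $O(1)$ terms can be absorbed in $O(\epsilon L)$.

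In a model every $\ell$ with $\re\ell>0$ on $D$ has $i\ell'(v)\geq0$. Hence
\[
h(y+\zeta v)=h(y)+\im\zeta\mbox{\quad and\quad}\Sigma_y=\{\im\zeta>-h(y)\}.
\]
We call $y+\Sigma_yv$ the {\em leaf} through $y$. A function $\ell$ that supports $D$ at $y-ih(y)v$ maps the leaf biholomorphically onto the right half-plane, so each leaf is an isometrically embedded copy of $\HH$. For $t\geq0$ define
\[
u_t(y):=y+i(e^{2t}-1)h(y)v.
\]
Then $h(u_ty)=e^{2t}h(y)$, $k(y,u_ty)=t$ and $I_y\subseteq I_{u_ty}$. The map $u_t$ is $2$-Lipschitz. Indeed, with $s=e^{2t}-1$, translation by $ish(y)v$ does not increase distances, and the distance from $y'+ish(y)v$ to $u_ty'$ is at most $\frac12|\log (h(y)/h(y'))|\leq k(y,y')$.

Let us say that $y,y'\in D$ {\em agree in coordinate $i$} if $d(\pi_iy,\pi_iy')\leq4K^2$.

\begin{lemma}\label{split}
The following assertions hold in every model.
\begin{enumerate}[(i)]
\item If $y$ and $y'$ agree in coordinate $i$, and $\sigma\in\R$ satisfies $|\sigma|\leq h(y')$, then $d(\pi_i(y+\sigma v),\pi_iy)=O(1)$.
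\item If $y$ and $y_i$ agree in coordinate $i$ for $i=1,\ldots,n$, then $h(y)\geq c\min_ih(y_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The maps $T_\sigma(p):=\pi(q(p)+\sigma v)$ are quasi-isometries of $\HH^n$ with constants $O(1)$. By \cite[Theorem 1.1.2]{KL} each is within distance $O(1)$ of a product of quasi-isometries of $\HH$ with constants $O(1)$, followed by a permutation of the factors. The permutations define a homomorphism from $\R$ to a finite group, so they are trivial. Hence $d(\pi_i(y+\sigma v),\pi_iy)$ changes by $O(1)$ when $y$ is replaced by $y'$. As $k(y',y'+\sigma v)\leq1$, this proves (i).

For (ii), apply (i) in each coordinate with $\sigma=\min_ih(y_i)$. This gives $k(y,y+\sigma v)=O(1)$, and so $\sigma=O(h(y))$ by (\ref{harnack}).
\end{proof}

The transverse volume $\mu$ can only shrink as one descends a leaf. The next lemma finds, near any point, a leaf along which it shrinks little. By a {\em flat} we mean a product of $n$ geodesic lines in $\HH^n$.

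\begin{lemma}\label{calibration}
For each $\epsilon>0$ the following holds for all sufficiently large $L$. If $(D,v,q)$ is a model, $Q$ is a flat and $p\in Q$, then there exists $y\in q(Q)$ with
\[
k(u_Ly,q(p))\leq\epsilon L\mbox{\quad and\quad}\mu(y)\geq e^{-\epsilon L}\mu(u_Ly).
\]
\end{lemma}
\begin{proof}
Suppose that $(D_j,v_j,q_j)$, $Q_j$, $p_j$ are counterexamples with $L_j\to\infty$. Identify $Q_j$ with $(\R^n,\|\cdot\|_\infty)$ so that $p_j=0$, and put $\alpha_j(s):=q_j(L_js)$ and $\beta_j:=u_{L_j}\circ\alpha_j$. Let $\omega$ be a non-principal ultrafilter, and let $(D_\omega,d)$ be the ultralimit of the spaces $(D_j,k/L_j)$ based at $\alpha_j(0)$. The maps $q_j$ give a bi-Lipschitz identification of $D_\omega$ with a product $T_1\times\cdots\times T_n$ of $\R$-trees. Under it the limit $\alpha$ of the $\alpha_j$ is a product of geodesic lines $l_i\colon\R\to T_i$. The limit $\beta$ of the $\beta_j$ is Lipschitz, and $d(\alpha(s),\beta(s))\leq 1$ for all $s$.

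We first show that
\begin{equation}\label{cover}
\alpha(\R^n)\subseteq\beta(\R^n).
\end{equation}
Fix $s\in\R^n$. Define $\chi_i\colon T_i\to\R$ by $\chi_i(a):=s_i\pm d(a,l_i(s_i))$, with the plus sign exactly on the component of $T_i\setminus\{l_i(s_i)\}$ that contains $l_i(s_i+1)$. This function is $1$-Lipschitz, satisfies $\chi_i(l_i(t))=t$, and takes the value $s_i$ only at $l_i(s_i)$. So $(\chi_1\times\cdots\times\chi_n)\circ\beta$ is a continuous self-map of $\R^n$ at bounded distance from the identity. By Brouwer's theorem it takes the value $s$, which proves (\ref{cover}).

Given $s,s'\in\mathbb{Q}^n$, Lempert's theorem provides holomorphic maps $f_j$ from $D_j$ to the right half-plane with $f_j(\alpha_j(s))=1$ and $f_j(\alpha_j(s'))=\exp(2k(\alpha_j(s),\alpha_j(s')))$. The functions $(\log|f_j|)/(2L_j)$ have a $1$-Lipschitz limit $\lambda\colon D_\omega\to\R$. We obtain a countable family of such functions, with
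\[
\sup_\lambda|\lambda\alpha(s)-\lambda\alpha(s')|=d(\alpha(s),\alpha(s'))\geq K^{-1}\|s-s'\|_\infty\mbox{\quad for all }s,s'\in\R^n.
\]
Integrating along lines shows that almost everywhere $\sup_\lambda|\partial_e(\lambda\alpha)|\geq K^{-1}\|e\|_\infty$ for all rational $e$, and hence for all $e$. So the gradients of the functions $\lambda\alpha$ span $\R^n$ almost everywhere. We can therefore choose $\Lambda=(\lambda_1,\ldots,\lambda_n)$ from the family such that $\Lambda\alpha$ has non-zero Jacobian on a subset of positive measure of $W:=\{\|s\|_\infty\leq\epsilon/(2K)\}$. By the area formula $\Lambda\alpha(W)$ has positive measure.

Let $V:=\{s\colon d(\beta(s),\alpha(0))<\epsilon\}$. By (\ref{cover}) we have $\Lambda\beta(V)\supseteq\Lambda\alpha(W)$, so the Jacobian of $\Lambda\beta$ does not vanish almost everywhere on $V$. Thus there is a closed cube $C\subset V$ with $\int_C\det (\Lambda\beta)'\neq0$. Let $f_{j,1},\ldots,f_{j,n}$ be the holomorphic functions defining $\Lambda$, and put
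\[
G_j:=\frac{1}{2L_j}(\log f_{j,1},\ldots,\log f_{j,n})\circ\beta_j\colon C\to\C^n.
\]
These maps are uniformly Lipschitz, and the imaginary parts of their coordinates are bounded by $\pi/(4L_j)$. So they converge uniformly along $\omega$ to $\Lambda\beta$. By the weak continuity of Jacobians, applied to the terms of the multilinear expansion of the complex determinant, $\int_C\det G_j'$ converges to $\int_C\det(\Lambda\beta)'$. Hence there is $\eta>0$ such that for $\omega$-almost all $j$ we have $|\det G_j'(s_j)|\geq\eta$ at some $s_j\in C$ where $\alpha_j$ and $\beta_j$ are differentiable.

Fix such a $j$, and write $y:=\alpha_j(s_j)$ and $x:=\beta_j(s_j)=u_{L_j}y$. Then $\det G_j'(s_j)=\det A\cdot\det(e_1,\ldots,e_n)$, where $e_i:=\partial_i\beta_j(s_j)/L_j$ and $A$ is the linear map with coordinates $f_{j,i}'(x)/(2f_{j,i}(x))$. By the Schwarz lemma $A$ maps $I_x$ into the unit polydisc, so $|\det A|^2=O(1/m(x))$. By (\ref{harnack}) we have $\|e_i\|_x\leq4K$ and $\|\partial_i\alpha_j(s_j)/L_j\|_y\leq2K$, and these two vectors are equal modulo $\C v_j$. So each $e_i/(5K)$ lies in the balanced convex set $\{e\in I_x\colon\bar e\in\bar I_y\}$, which has volume $O(h(x)^2\mu(y))$. It follows that $|\det(e_1,\ldots,e_n)|^2=O(h(x)^2\mu(y))$, and (\ref{fubini}) gives
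\[
\eta^2=O(\mu(y)/\mu(x)).
\]
As $C\subset V$, the point $y$ satisfies both inequalities of the lemma for $\omega$-almost all $j$. This is a contradiction.
\end{proof}

By a {\em height function} on $\HH$ we mean a function $\frac12\log\im g$, where $g$ is an automorphism of $\HH$. It is $1$-Lipschitz, and its superlevel sets are horoballs.

\begin{proposition}\label{prop:model}
There is a constant $K_1\geq1$, depending only on $n$ and $K$, such that the following holds for small $\epsilon$, large $L$ and $r:=K_1L$. Let $(D,v,q)$ be a model, let $b$ be a height function, and let $x=q(a,z)$. Suppose that $h(q(a',z))\geq e^rh(x)$ for some $a'\in\HH$. Then there exists $y\in D$ such that:
\begin{enumerate}[(i)]
\item $k(u_Ly,x)\leq\epsilon L+1$ and $\mu(y)\geq e^{-O(\epsilon L)}\mu(x)$.
\item For $0\leq\sigma\leq h(u_Ly)$ the point $a_\sigma:=\pi_1(y+\sigma v)$ satisfies
\[
k(y+\sigma v,q(a_\sigma,z))=O(\epsilon L)\mbox{\quad and\quad}b(a_\sigma)\leq b(a)+O(\epsilon L).
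\]
\item For each such $\sigma$ there is $a_\sigma'\in\HH$ with $d(a_\sigma,a'_\sigma)\leq2Kr$ and $h(q(a'_\sigma,z))>e^rh(q(a_\sigma,z))$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $k(w,x)\leq3L$, then $q(a',\pi'w)$ is within $O(L)$ of $q(a',z)$. So we can choose $K_1$ such that
\begin{equation}\label{margin}
h(q(a',\pi'w))\geq e^Lh(x)\mbox{\quad whenever }k(w,x)\leq3L.
\end{equation}
By Lemma \ref{split}(i) it follows that
\begin{equation}\label{inactive}
d(\pi'(w+\sigma v),\pi'w)=O(1)\mbox{\quad whenever $k(w,x)\leq3L$ and $|\sigma|\leq e^Lh(x)$.}
\end{equation}

We first find a point $y$ as in Lemma \ref{calibration} with $\pi'y$ close to $z$. Let $J:=\lceil e^{C\epsilon L}\rceil$, where $C$ will depend only on $n$ and $K$. Through each coordinate of $z$ draw $J$ geodesic lines at equal angles, and fix a line through $a$. Using the $j$-th line in each of the last $n-1$ factors, we get flats $Q_1,\ldots,Q_J$ through $(a,z)$. Let $y_j\in q(Q_j)$ be given by Lemma \ref{calibration}. The sets $\bar y_j+\frac12\bar I_{y_j}$ have volume at least $e^{-O(\epsilon L)}\mu(x)$. They all lie in $\bar x+2e^{2\epsilon L}\bar I_x$ by (\ref{harnack}), since $I_{y_j}\subseteq I_{u_Ly_j}$. So if $C$ is large enough, two of them meet, say those with indices $j\neq l$.

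This means that there are points $w$ and $w'$ on one leaf, within distance $1$ of $y_j$ and $y_l$ respectively. Write $w'=w+(\sigma+it)v$. The points $u_Lw$ and $u_Lw'$ are within $O(\epsilon L)$ of $x$, so $|\sigma|\leq e^{O(\epsilon L)}h(x)\leq e^Lh(x)$ and $|\log (h(w)/h(w'))|=O(\epsilon L)$. The second bound gives $k(w+\sigma v,w')=O(\epsilon L)$, and then (\ref{inactive}) gives $d(\pi'y_j,\pi'y_l)=O(\epsilon L)$. In each factor, a point on the $j$-th line at distance $s$ from the centre is at least $s-\log J-O(1)$ away from the $l$-th line. So $y:=y_j$ satisfies
\begin{equation}\label{nodrift}
d(\pi'y,z)=O(\epsilon L).
\end{equation}

Let $H:=h(u_Ly)$, and consider the rectangle
\[
S:=\{y+\zeta v\colon0\leq\re\zeta\leq3H,\ 0\leq\im\zeta\leq H-h(y)\}.
\]
It lies within $3L$ of $x$, and $3H\leq e^Lh(x)$. We claim that $\pi_1$ is a quasi-isometric embedding of $(S,k)$ with constants $O(1)$. Let $w,w'\in S$, and put $t:=1+d(\pi_1w,\pi_1w')$. The point $w'$ agrees in the first coordinate with $q(\pi_1w',\pi'w)$, which is within $O(t)$ of $w$. In the other coordinates it agrees with $q(a',\pi'w')$. So Lemma \ref{split}(ii) and (\ref{margin}) give $h(w')\geq e^{-O(t)}h(w)$, and the same holds with $w$ and $w'$ interchanged. Thus $w'$ is within $O(t)$ of a point $w+\sigma v$ with $|\sigma|\leq3H$. By (\ref{inactive}) we get $d(\pi'w,\pi'w')=O(t)$, and hence $k(w,w')=O(t)$. This proves the claim.

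Now let $\sigma\in[0,H]$ and $\sigma'\in[2H,3H]$. Consider the path in $S$ that goes vertically from $y+\sigma v$ to the top, then horizontally, and then vertically down to $y+\sigma'v$. It is a quasi-geodesic with absolute constants, and it passes within $\epsilon L+2$ of $x$. By the claim and the Morse lemma, the geodesic from $\pi_1(y+\sigma v)$ to $\pi_1(y+\sigma'v)$ passes within $O(\epsilon L)$ of $a$. As horoballs are convex, one of its endpoints satisfies $b\leq b(a)+O(\epsilon L)$. This inequality therefore holds for all parameters in $[0,H]$, or for all parameters in $[2H,3H]$. In the second case we replace $y$ by $y+2Hv$. Then (i) holds, and (ii) follows from (\ref{inactive}) and (\ref{nodrift}).

For (iii), let $x_\sigma:=q(a_\sigma,z)$ and $a'_\sigma:=\pi_1u_r(x_\sigma)$. Then $d(a_\sigma,a'_\sigma)\leq Kr+O(1)\leq 2Kr$. By (i) and (ii) we have $h(x_\sigma)\leq e^{-L}h(x)$. The point $q(a'_\sigma,z)$ agrees with $u_r(x_\sigma)$ in the first coordinate and with $q(a',z)$ in the others. So Lemma \ref{split}(ii) gives
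\[
h(q(a'_\sigma,z))\geq c\min\{e^{2r},e^{r+L}\}h(x_\sigma)>e^rh(x_\sigma),
\]
which completes the proof.
\end{proof}

\subsection{Cusps}
We now assume the hypotheses of Theorem \ref{thm:main}. Extend $F\psi_i$ to $\HH^n$ by the coordinatewise nearest point retraction onto $P_i$, and let $q_i\colon\HH^n\to\Omega$ be a Lipschitz map at bounded distance from it, as in Lemma \ref{lipschitz}.

Suppose that the points $p^j\in P_i$ have depth tending to infinity. Normalise $\Omega$ at $q_i(p^j)$, and move $p^j$ to a fixed point of $\HH^n$ by automorphisms of the factors. By Lemma \ref{frankel} and the Arzel\`a--Ascoli theorem, a subsequence of the resulting domains and maps converges to a domain $D$ and a map $q\colon\HH^n\to D$. We call this a {\em limit at $(p^j)$}. By (C1) there is a constant $K$ such that every limit satisfies (\ref{qi}) and has $K$-dense image. We take $K$ so large that it also bounds the constants of $F$, the additive constant in (C1) and the distance between $q_i$ and $F\psi_i$, and that $q_i$ satisfies (\ref{qi}) on $P_i$. By Lemma \ref{lipschitz} we have $N=n$. If $q_i(p^j)$ is $\Phi_j$-flat with respect to some $v_j$, and $\Phi_j\to\infty$, then the limit is a model.

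Fix $\epsilon$, $L$ and $r$ as in Proposition \ref{prop:model}. Given $v$ and $i\geq1$, we call $p\in P_i$ {\em aligned} if there is a point $p'$, which differs from $p$ only in the $i$-th coordinate, such that
\[
d(p,p')\leq2Kr\mbox{\quad and\quad}h(q_i(p'))\geq e^rh(q_i(p)).
\]

\begin{lemma}\label{start}
For each $R_0$ there exist $v\neq0$, $i\geq1$ and an aligned point $p\in P_i$ of depth at least $R_0$ such that $q_i(p)$ is $R_0$-flat.
\end{lemma}
\begin{proof}
Take any limit at a sequence in $P_0$. Intersect the limit domain with a complex line through $0$, and choose a boundary point of this planar convex domain with a unique supporting line. Points that approach it along the normal are $\Phi$-flat with $\Phi\to\infty$. Transferring them to $\Omega$, we find $p^j\in P_0$ of depth at least $j$ such that $q_0(p^j)$ is $j$-flat with respect to some $v_j$. A limit at $(p^j)$ is a model $(D,v,q)$.

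Take $y\in D$, let $w:=\pi(u_ry)$, and let $w^i$ be obtained from $w$ by replacing its $i$-th coordinate by $\pi_iy$. By Lemma \ref{split}(ii) there is an $i$ with $h(q(w^i))=O(h(y))$. So
\[
h(q(w))\geq ce^{2r}h(q(w^i))\mbox{\quad and\quad}d(w,w^i)\leq Kr+O(1).
\]
For large $j$ the two corresponding points of $P_0$ satisfy the same estimates for $q_0$ and $v_j$. They lie at bounded distance from $p^j$, so their depth and the flatness of their images tend to infinity. By (C2) they give two points of $P_i$ that differ only in the $i$-th coordinate, and for these the estimates hold for $q_i$ with new constants. As $r$ is large, the lemma follows.
\end{proof}

Let us say that $y\in\Omega$ lies {\em below} $x\in\Omega$ if
\[
y=x+\zeta v\mbox{ with }|\zeta|<3h(x),\mbox{\quad and\quad}e^{-2L-1}<h(y)/h(x)<e^{-2L+1}.
\]
Integrating $1/h$ along a segment and using the concavity of $h$, we see that then $k(x,y)=O(L)$. In the same way,
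\begin{equation}\label{parent}
k(x,x')\leq3(1+e^2)<26\mbox{\quad if some point lies below both $x$ and $x'$.}
\end{equation}
We state the next lemma for $i=1$. It holds for each $i\geq 1$ after reordering the factors.

\begin{lemma}\label{step}
There exists $R\geq e^{3L}$ with the following property. Let $v\neq0$ and let $b$ be a height function. Suppose that $(a,z)\in P_1$ is aligned and has depth at least $R$, and that $x:=q_1(a,z)$ is $R$-flat. Then there is a compact set $E(a)\subset\Omega$ such that:
\begin{enumerate}[(i)]
\item $\vol E(a)\geq e^{-2L-O(\epsilon L)}m(x)$.
\item Each $y\in E(a)$ lies below a point within distance $2\epsilon L$ of $x$.
\item For each $y\in E(a)$ there is $a_y\in\HH$ such that $(a_y,z)$ is aligned, $k(y,q_1(a_y,z))=O(\epsilon L)$, and $b(a_y)\leq b(a)+O(\epsilon L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Otherwise there are counterexamples with $R\to\infty$. Pass to a limit at the points $(a,z)$, choosing the automorphisms of the first factor so that $b-b(a)$ becomes a fixed height function. The limit is a model that satisfies the hypothesis of Proposition \ref{prop:model}. Let $y$ be given by that proposition, let $H:=h(u_Ly)$, and put
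\[
E:=\{y'+\sigma v\colon\|y'-y\|_y\leq1/4,\ 0\leq\sigma\leq H\}.
\]
Over each point of $\bar y+\frac18\bar I_y$ the fibre of $E$ has area at least $h(y)H/4$. So by (\ref{fubini}),
\[
\vol E\geq c\,\mu(y)e^{-2L}H^2\geq e^{-2L-O(\epsilon L)}m(x).
\]
As $h(y')\geq\frac34h(y)$, the point $y'+\sigma v$ lies below $u_Ly'$, and $k(u_Ly',x)\leq\epsilon L+2<2\epsilon L$. Finitely many of the points $y+\sigma v$ are $1$-dense in $E$, so finitely many of the $a_\sigma$ suffice for (iii).

The relation ``below'' and the inequality for $h$ in Proposition \ref{prop:model}(iii) are strict. By uniform convergence on compact sets, $E$ therefore has properties (i)--(iii) in the approximating domains from some index on. This is a contradiction.
\end{proof}

We can now prove Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the discussion after Lemma \ref{frankel}, it suffices to find $\Phi$-long points in $F(M_0)$ with $\Phi$ arbitrarily large. Let $R$ be as in Lemma \ref{step}, valid for all $i\geq1$, and put $\Phi_0:=8Re^L$. The number $R_0\geq R$ will be chosen below in terms of $n$, $K$, $L$ and $R$. Take $v$, $i$ and $p$ from Lemma \ref{start}. We may assume that $i=1$, and we write $p=(a_0,z)$ and $x(a):=q_1(a,z)$. Normalise $\Omega$ at $x(a_0)$, and scale $v$ so that $h(x(a_0))=1$.

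Call $a\in\HH$ {\em admissible} if $(a,z)$ is aligned and $x(a)$ is $R$-flat. The depth of $(a,z)$ does not depend on $a$, so Lemma \ref{step} applies to every admissible point. Let $\theta(a)$ be the distance from $a$ to $\HH\setminus U_1$, where $U_1$ is as in (C3). If $a\in U_1$, we apply Lemma \ref{step} with the height function that equals $\theta$ on the horoball containing $a$. Otherwise we use any height function. For $y\in E(a)$ we have $d(a,a_y)=O(L)$. So either $a$ and $a_y$ lie in the same horoball, or $\theta(a_y)=O(L)$. Hence
\begin{equation}\label{theta}
\theta(a_y)\leq\max\{\theta(a)+O(\epsilon L),\,O(L)\}.
\end{equation}

We claim that $a_y$ is admissible if $y\in E(a)$ is $\Phi_0$-long. Write $w:=x(a_y)$. Then $w$ is $8R$-long. Let $x'$ be a point within $2\epsilon L$ of $x(a)$ below which $y$ lies. Then $x'$ is $Re^{-8\epsilon L}$-flat, and $\Sigma_y$ is a translate of $\Sigma_{x'}$ by less than $3h(x')$. Moreover, $h(w)=e^{-2L+O(\epsilon L)}h(x')$. So by (\ref{harnack}) the set $\Sigma_w$ contains a closed half-disc of radius $4Rh(w)$, whose centre has modulus at most $e^{3L}h(w)\leq Rh(w)$. This half-disc contains a point of modulus at most $5Rh(w)$ at distance at least $2Rh(w)$ from the line of the long segment. That point and the segment span a triangle in $\Sigma_w$, and the lines of its other two sides are at distance at least $\frac{16}{13}Rh(w)$ from $0$. Thus $w$ is $R$-flat, which proves the claim.

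We now define finite sets $G_0,G_1,\ldots$ of admissible points. Let $G_0:=\{a_0\}$. Given $G_{g-1}$, put
\[
E_g:=\bigcup_{a\in G_{g-1}}E(a)\mbox{\quad and\quad}E_g':=\{y\in E_g\colon y\mbox{ is $\Phi_0$-long}\}.
\]
Let $G_g$ be a maximal subset of $\{a_y\colon y\in E'_g\}$ for which the points $x(a)$ are pairwise at least $5\epsilon L$ apart. By (\ref{parent}) and Lemma \ref{step}(ii), the sets $E(a)$ with $a\in G_g$ are disjoint. By maximality, balls of radius $O(\epsilon L)$ about the points $x(a)$ cover $E_g'$. Therefore
\begin{equation}\label{growth}
\vol E_{g+1}\geq e^{-2L-O(\epsilon L)}\sum_{a\in G_g}m(x(a))\geq e^{-2L-O(\epsilon L)}\vol E'_g.
\end{equation}
The normalisation gives $\vol E_1\geq e^{-2L-O(\epsilon L)}$.

Next we bound the volume of the points of $E_g$ that are not long. By induction, $h\leq e^{-2gL+O(\epsilon gL)}$ on $E_g$. Let $s(x)$ be the largest Euclidean norm on the closure of $I_x$. By (\ref{harnack}), a move of Kobayashi length $O(\epsilon L)$ from $x$ multiplies $s$ by at most $e^{O(\epsilon L)}$, and has Euclidean length at most $e^{O(\epsilon L)}s(x)$. If $y=x+\zeta v$ lies below $x$, then $|y-x|\leq3s(x)$. Also $x=\frac14y+\frac34(x-\zeta v/3)$, so convexity gives $s(y)\leq4s(x)$. It follows that $E_g$ lies in the Euclidean ball of radius $e^{O(\epsilon gL)}$ about $0$. As $1\leq|v|\leq n$, Lemma \ref{planar} and Fubini's theorem give
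\begin{equation}\label{bad}
\vol\{y\in E_g\colon y\mbox{ is not $\Phi$-long}\}\leq\Phi^3e^{-4gL+O(\epsilon gL)}\leq\Phi^3e^{-15gL/4}
\end{equation}
for all $\Phi\geq1$, provided that $\epsilon$ is small.

Choose $g_0$ with $e^{3g_0L/2}\geq2\Phi_0^3$. The set $E_g$ lies within $O(gL)$ of $x(a_0)$, so we can choose $R_0$ such that $E'_g=E_g$ for all $g\leq g_0$. We show by induction that
\begin{equation}\label{good}
\vol E_g\geq e^{-9gL/4}\mbox{\quad for all }g\geq1.
\end{equation}
This holds for $g=1$. If it holds for $g$, then $\vol E'_g\geq\frac12\vol E_g$. This is clear for $g\leq g_0$, and follows from (\ref{bad}) for $g>g_0$. Now (\ref{growth}) gives (\ref{good}) for $g+1$, as $\epsilon$ is small.

Finally, apply (\ref{bad}) with $\Phi=e^{gL/3}$. Comparing with (\ref{good}), we find a point $y_g\in E_g$ that is $e^{gL/3}$-long. By (\ref{theta}), (C1) and (C3), there is a point $x_g\in F(M_0)$ with $k(x_g,y_g)\leq O(\epsilon gL)+C$, where $C$ is independent of $g$. So $x_g$ is $\Phi_g$-long, where
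\[
\log\Phi_g=gL/3-O(\epsilon gL)-4C.
\]
For small $\epsilon$ this tends to infinity with $g$, which completes the proof.
\end{proof}

\section{Teichm\"uller spaces}
Let $S$ be a surface of genus $g$ with $m$ punctures, where $n=3g-3+m\geq2$, and write $\T:=\T_{g,m}$. Let $M_0$ be an orbit of the mapping class group in $\T$. To derive Theorem \ref{thm:teich} we recall two results on the geometry of $\T$.

The first is the product regions theorem. Fix a pants decomposition $\gamma_1,\ldots,\gamma_n$, with Fenchel--Nielsen lengths $\ell_j$ and twists $t_j$ normalised as in \cite{Mi}. For a subset $\Gamma$ of these curves, let $S_\Gamma$ be the surface obtained by cutting along $\Gamma$ and replacing the boundary curves by punctures. The coordinates of the remaining curves define a point $\Pi_\Gamma(X)\in\T(S_\Gamma)$, and
\[
X\mapsto\left(\Pi_\Gamma(X),\,(t_j+i/\ell_j)_{\gamma_j\in\Gamma}\right)
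\]
is a homeomorphism from $\T$ onto $\T(S_\Gamma)\times\HH^\Gamma$. By \cite[Theorem 6.1]{Mi}, if $\epsilon_0$ is small and the product has the sup-metric, then this map preserves distances up to an additive constant on the set where all curves of $\Gamma$ have length at most $\epsilon_0$. For $X$ in that set, the complement in $X$ of the collars about $\Gamma$ embeds in $\Pi_\Gamma(X)$ by a uniformly quasiconformal map that respects the markings, see \cite[Section 6]{Mi} and also \cite{BMMS}.

\begin{lemma}\label{cusp}
The space $\T$ has a cusp of rank $n$ relative to $M_0$.
\end{lemma}
\begin{proof}
Let $\Gamma_0:=\{\gamma_1,\ldots,\gamma_n\}$ and $\Gamma_i:=\Gamma_0\setminus\{\gamma_i\}$. Then $\T(S_{\Gamma_0})$ is a point. For $i\geq1$, the space $\T(S_{\Gamma_i})$ is $\T_{1,1}$ or $\T_{0,4}$, and hence isometric to $\HH$. After a dilation of the remaining factors, the inverses of the maps above give maps $\psi_i\colon P_i\to\T$ that preserve distances up to an additive constant. By Wolpert's inequality a move of length $t$ in $\T$ multiplies each $\ell_j$ by at most $e^{2t}$, which gives the second part of (C1). Property (C2) holds because $\Pi_{\Gamma_i}(X)$ depends only on $\ell_i$ and $t_i$.

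For (C3), let $U_i\subset\T(S_{\Gamma_i})$ be the set where some essential non-peripheral simple closed curve has extremal length less than a small constant. This is a union of disjoint open horoballs. Let $X=\psi_i(p)$, where $p_i\notin U_i$ and the other coordinates are fixed. The curves of $\Gamma_i$ have fixed lengths, and curves that cross them are long by the collar lemma. Any other very short curve would have a collar of large modulus disjoint from the collars about $\Gamma_i$, which would force $p_i\in U_i$. So the systole of $X$ is bounded below, and $d(X,M_0)$ is bounded by Mumford's compactness theorem.
\end{proof}

The second result is quasi-isometric rigidity \cite[Theorem 1.1]{EMR}, see also \cite{Bo}. For $n\geq2$, every quasi-isometry of $\T$ lies within a bounded distance of an isometry, and the bound depends only on $S$ and the quasi-isometry constants. By \cite{Ro,EK} the isometries are induced by extended mapping classes, once $\T_{1,2}$ is identified with $\T_{0,5}$. In particular, the isometry group acts properly discontinuously. An isometry at finite distance from the identity fixes every simple closed curve by Wolpert's inequality, so there are only finitely many such isometries.

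\begin{lemma}\label{noflow}
If a hyperbolic convex domain $D$ satisfies $D+\R v=D$ for some $v\neq0$, then $(D,k_D)$ is not quasi-isometric to $\T$.
\end{lemma}
\begin{proof}
Suppose that it is. The translations by $\sigma v$ then give quasi-isometries $T_\sigma$ of $\T$ with uniform constants, and their classes modulo bounded distance define a homomorphism $\rho$ from $\R$ to the quasi-isometry group of $\T$. Each $T_\sigma$ is uniformly close to an isometry $f_\sigma$. For $|\sigma|\leq1$ these isometries move a base point a bounded distance, so $\rho([-1,1])$ is finite, say with $J$ elements.

For $|\sigma|\leq1/J$, two of $\rho(0),\rho(\sigma),\ldots,\rho(J\sigma)$ coincide, and hence $\rho(J!\,\sigma)$ is trivial. So $\rho$ is trivial near $0$, and therefore on $\R$. Thus every $f_\sigma$ is at finite distance from the identity, and the set $\{f_\sigma\colon\sigma\in\R\}$ is finite. It follows that the line $x+\R v$ is bounded in $(D,k_D)$ for $x\in D$. This is impossible, as closed balls are compact.
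\end{proof}

Theorem \ref{thm:teich} now follows quickly.

\begin{proof}[Proof of Theorem \ref{thm:teich}]
A convex domain is affinely the product of some $\C^l$ with a hyperbolic convex domain or a point, and the first factor does not contribute to the Kobayashi pseudodistance. So suppose that $F\colon\T\to\Omega$ is a quasi-isometry with $\Omega$ hyperbolic. By Lemma \ref{cusp} we can apply Theorem \ref{thm:main}, which gives $x_j$, $A_j$ and $D$. Fix $X_0\in M_0$, and choose mapping classes $\varphi_j$ with $x_j=F(\varphi_jX_0)$. The maps $A_j\circ F\circ\varphi_j\colon\T\to A_j\Omega$ are quasi-isometries with the same constants, and they send $X_0$ to $0$. As the spaces are proper and the Kobayashi distances converge locally uniformly, their pointwise limit along a non-principal ultrafilter is a quasi-isometry from $\T$ to $D$. This contradicts Lemma \ref{noflow}.
\end{proof}

\begin{remark}
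The bound on the dimension in Theorem \ref{thm:teich} is sharp, since $\T_{1,1}$ and $\T_{0,4}$ are discs. The theorem gives a proof that $\T$ has no convex realisation which does not compare the Carath\'eodory and Teichm\"uller distances. It does not contain the local results of \cite{GS,Loc}, as we use convexity of the whole domain.
\end{remark}

It would be interesting to know whether Theorem \ref{thm:teich} extends to $\C$-convex domains, and whether $\T$ can be quasi-isometric to a real convex domain with the Hilbert metric. The second question would need a different argument, as Lemma \ref{calibration} depends on holomorphic volume forms.

\end{document}
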